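\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\renewcommand\H{{\mathbf{H}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\Lag{{\mathcal{L}}}
\newcommand\Cone{{\mathcal{C}}}
\newcommand\Hess{{\operatorname{Hess}}}
\newcommand\eps{{\varepsilon}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Global regularity of wave maps from the small energy theory]{Global regularity of wave maps into hyperbolic space from the small energy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that wave maps from $\R^{1+2}$ to $\H^m$ with classical data of arbitrary size are globally smooth. The small energy theorem is used as a black box. Beyond it we need no induction on energy, no choice of gauge and no multilinear estimate.

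The new step excludes concentration of energy along a light cone. In that scenario each small piece of the cone is determined, over an arbitrarily long range of scales, by data which have small energy in a suitable Lorentz frame. This makes a scale-invariant $H^2$ norm contract towards the tip.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large data Cauchy problem for energy-critical wave maps into hyperbolic space. We first fix the objects involved.

Give $\R^{1+2}$ the metric $g=-dt^2+dx^2$. Write $\nabla$ for the spatial gradient, $\partial=(\partial_t,\nabla)$, and $\Box=-\partial_t^2+\Delta$. A smooth map $\phi$ from a region of $\R^{1+2}$ to a Riemannian manifold is a \emph{wave map} if
\begin{equation}\label{wm}
D^\alpha\partial_\alpha\phi=0,
\end{equation}
where $D$ is the pull-back of the Levi-Civita connection. Its \emph{energy density} and \emph{flux density} are
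$$ e=e[\phi]:=\tfrac12|\partial\phi|^2,\qquad f=f[\phi]:=\tfrac12|\nabla\phi+\omega\,\partial_t\phi|^2,\qquad \omega:=x/|x|. $$
The equation is invariant under translations, time reversal, Lorentz transformations and dilations. The energy $\int_{\R^2}e\,dx$ is conserved, and dilations do not change it.

Let $m\geq1$, and let $\H=\H^m$ be hyperbolic space of curvature $-1$, realised as a hyperboloid in $\R^{1+m}$. \emph{Classical data} are pairs $(\phi_0,\phi_1)$ with $\phi_0:\R^2\to\H$ and $\phi_1(x)\in T_{\phi_0(x)}\H$, such that $\phi_1$ is Schwartz and $\phi_0$ is Schwartz up to a constant. A wave map $\phi:I\times\R^2\to\H$ is \emph{classical} if, up to a constant, it is a smooth function of $t$ with values in the Schwartz space.

\begin{theorem}[Global regularity]\label{main}
For all classical data $(\phi_0,\phi_1)$ there is exactly one classical wave map $\phi:\R\times\R^2\to\H$ with $(\phi,\partial_t\phi)|_{t=0}=(\phi_0,\phi_1)$.
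\end{theorem}

This is the conjecture established by Tao in the series \cite{tao36}, \cite{tao7}; see \cite[Conjecture 1.1]{tao7}. It was also proved by Sterbenz and Tataru \cite{st1}, \cite{st2}, as a case of their threshold theorem, and for $m=2$ by Krieger and Schlag \cite{ks}. Each of these proofs extends the function space machinery of the small energy theory to large solutions, and then runs an induction on energy. The shortest one known to us is that of Sterbenz and Tataru. It has a geometric part \cite{st2} and a much longer analytic part \cite{st1}, the energy dispersion theorem. The analytic part is what allows them to handle energy that gathers along the boundary of a light cone.

We show that no large data perturbation theory is needed. Our only input from the critical theory is the following earlier result of Tataru \cite{tataru}, which extends work of Tao \cite{tao2} on spheres (see also Krieger \cite{krieger} for $\H^2$).

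\begin{theorem}[Small energy theorem \cite{tataru}]\label{small}
Let $M\subset\R^N$ be a compact submanifold without boundary. There is $\eps_0>0$ such that all smooth data for maps into $M$ which are constant outside a compact set, and have energy at most $\eps_0$, generate a smooth wave map $u:\R^{1+2}\to M$. Moreover:
\begin{itemize}
\item[(i)] (Persistence of regularity) $\sup_{t\in\R}\|\nabla\partial u(t)\|_{L^2(\R^2)}\lesssim\|\nabla\partial u(0)\|_{L^2(\R^2)}$.
\item[(ii)] (Modulation bound) For all integers $j\leq k$, the spacetime Fourier transform of $\nabla u$ obeys
$$\int_{|\xi|\sim2^k,\ ||\tau|-|\xi||\sim2^j}|\widehat{\nabla u}(\tau,\xi)|^2\,d\tau d\xi\lesssim2^{-j}.$$
\end{itemize}
The implied constants depend only on $M$.
\end{theorem}

Part (i) is the case $s=2$ of the global $\dot H^s\times\dot H^{s-1}$ bounds for smooth solutions in \cite{tataru}. Part (ii) is the $\dot X^{1,1/2}_\infty$ component of the bound in the solution space $S$; see \cite[Theorem 1.1]{st2} and the paragraph preceding it.

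We place a putative singularity at the origin, and reverse time so that the solution lives in $t>0$. Say that a wave map on $(0,2]\times\R^2$ is \emph{null concentrated} if
\begin{equation}\label{null}
\lim_{t\to0}\int_{|x|\leq2t}\Big(f+\Big|1-\frac{|x|}{t}\Big|\,e\Big)(t,x)\,dx=0.
\end{equation}
In other words, any energy which reaches the origin lies on the light cone and moves along its generators. Theorem \ref{main} will follow from two statements.

\begin{theorem}[Null concentration implies regularity]\label{nullreg}
Let $M\subset\R^N$ be any compact submanifold without boundary. Let $u:(0,2]\times\R^2\to M$ be a null concentrated wave map whose energy is at most $E<\infty$ at each time. Then $u$ extends smoothly to a neighbourhood of the origin.
\end{theorem}

\begin{theorem}[Negative curvature implies null concentration]\label{negnull}
Every classical wave map $\phi:(0,2]\times\R^2\to\H$ is null concentrated.
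\end{theorem}

Theorem \ref{nullreg} takes the place of the large data analysis in the earlier proofs, and its mechanism is simple. A small region near the cone at time $t$ is determined by the data on a disc at time $Kt$. However large $K$ is, this disc meets the cone only in a short arc. By \eqref{null}, nearly all the energy on the disc then moves in nearly one null direction, so a Lorentz boost makes it small. The size of the boost and the number of regions required depend on $E$, but not on $K$. Theorem \ref{small}(i) therefore bounds the $\dot H^2$ norm at time $t$ in terms of that at time $Kt$, losing a constant independent of $K$. Scaling gains a power of $K$, which beats this loss.

Section \ref{local-sec} draws two consequences from Theorem \ref{small}. Theorem \ref{nullreg} is proved in Section \ref{null-sec}, and Theorem \ref{negnull} in Sections \ref{self-sec} and \ref{mor-sec}. Our argument is qualitative: it does not recover the uniform spacetime bounds and scattering statements that are derived as further consequences in the last section of \cite{tao7}.

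\subsection{Sources of the ideas}

The closest earlier work is \cite{st2}, and the proof of Theorem \ref{negnull} follows its outline. From it we take the passage to a compact quotient, the shifted Morawetz estimate with its pigeonholing, the selection of a concentration scale, and the use of Theorem \ref{small}(ii) to obtain strong convergence. The Morawetz estimate goes back to Grillakis \cite{grillakis} and Tao \cite{tao36}, and bubbling analysis for wave maps to Struwe \cite{struwe}. Where \cite{st2} extracts a harmonic map and applies regularity and rigidity theorems to it, we compose with a convex function on the target, a classical device for harmonic maps \cite{gordon}.

Energy on the boundary of the cone was also studied by Duyckaerts, Jia, Kenig and Merle \cite{djkm}, for blowup just above the ground state energy, by means of a channel of energy inequality. We have not seen the argument of Section \ref{null-sec} elsewhere. Its last step is an iteration of the kind familiar from Morrey--Campanato theory, and the averaging in Appendix \ref{ext-sec} is in the spirit of the Federer--Fleming deformation theorem.

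\section{Notation and classical facts}

\subsection{Asymptotic notation}

Both $X\lesssim Y$ and $X=O(Y)$ mean $|X|\leq CY$, where $C$ may depend on the target and on any parameters shown as subscripts. A quantity which tends to zero as $n\to\infty$ is written $o(1)$. We let $B(x,r)$ be the closed disc, put $B_r:=B(0,r)$, and write
$$\E(\phi;t,B):=\int_Be[\phi](t,x)\,dx.$$

\subsection{Energy identities}

Put $\Lag:=|\nabla\phi|^2-|\partial_t\phi|^2$ and $P:=\langle\partial_t\phi,\nabla\phi\rangle$. The tensor
$$T_{\alpha\beta}:=\langle\partial_\alpha\phi,\partial_\beta\phi\rangle-\tfrac12g_{\alpha\beta}\Lag$$
is divergence free by \eqref{wm}. Its trace is $-\frac12\Lag$, and $T_{00}=e$, $T_{0j}=P_j$. With $L:=\partial_t+\omega\cdot\nabla$, and $\partial_\vartheta$ the angular derivative, we have
\begin{equation}\label{fform}
f=e+\omega\cdot P=\tfrac12\big(|L\phi|^2+|x|^{-2}|\partial_\vartheta\phi|^2\big),\qquad0\leq f\leq2e.
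\end{equation}
The divergence theorem gives
\begin{equation}\label{flux}
\frac{d}{dt}\E(\phi;t,B_t)=\int_{|x|=t}f
\end{equation}
and the local energy inequality
\begin{equation}\label{locen}
\E(\phi;t,B(x,r))\leq\E(\phi;t',B(x,r+|t-t'|)).
\end{equation}

\subsection{The target}

Hyperbolic space has a compact quotient manifold \cite{borel}, which embeds isometrically in some $\R^N$ \cite{nash}. We thus fix a local isometry $\iota:\H\to M\subset\R^N$ with $M$ compact. If $\phi$ is a wave map then so is $\iota\circ\phi$, with the same densities $e,f,\Lag$. Derivatives of maps into $M$ are always taken in $\R^N$.

Let $d$ be the distance on $\H$. If $U$ is a bounded convex domain and $\phi:\overline U\to\H$ is smooth, integration along segments gives $\int_U\int_Ud(\phi(y),\phi(z))\,dydz\lesssim_U\int_U|\partial\phi|$. Hence
\begin{equation}\label{poincare}
\int_Ud(\phi,p)\lesssim_U\int_U|\partial\phi|\qquad\hbox{for some }p\in\H.
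\end{equation}

\subsection{The classical Cauchy problem}

We use three standard facts about semilinear wave equations; see \cite{ss}, \cite{sogge}.
\begin{itemize}
\item[(a)] A smooth wave map on $\{t\in I,\ |x|\leq R-|t|\}$, where the interval $I$ contains $0$, is determined by its data at $t=0$.
\item[(b)] Classical data have a unique maximal classical development, on an open time interval. Near a finite endpoint of this interval $\partial\phi$ is unbounded.
\item[(c)] Given $T$, classical data which are close enough to a constant in $H^3\times H^2$ have a classical development on $[-T,T]$.
\end{itemize}
For (b) and (c) one writes \eqref{wm} in global coordinates on $\H$. A bound on $\partial\phi$ confines $\phi$ to a compact set, and energy estimates with weights $\langle x\rangle^j$ then propagate the Schwartz norms.

\begin{proof}[Proof of Theorem \ref{main} from Theorems \ref{nullreg} and \ref{negnull}]
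Suppose that the maximal development $\phi$ has a finite endpoint $T_*$. Cut off the data in coordinates, so that they are constant on a large disc and unchanged outside its double. By (c) and (a), $\partial\phi$ stays bounded up to time $T_*$ for large $|x|$. By (b) and compactness there is thus a point $(T_*,x_*)$ near which $\partial\phi$ is unbounded. Using the symmetries, we may assume that this point is the origin and that $\phi$ is classical on $(0,2]\times\R^2$. By Theorem \ref{negnull}, $u=\iota\circ\phi$ is null concentrated. By Theorem \ref{nullreg}, $|\partial\phi|=|\partial u|$ is bounded near the origin, a contradiction.
\end{proof}

\section{Consequences of the small energy theorem}\label{local-sec}

Throughout this section and the next, $M\subset\R^N$ is an arbitrary compact target. In the first lemma it matters that the constants do not depend on the ratio $R/h$.

\begin{lemma}[Localisation]\label{local}
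There is $\eps_1>0$, depending only on $M$, with the following property. Let $0<h\leq R$, let $I$ be an interval containing $0$, and let $u$ be a wave map from $\{t\in I,\ |x|\leq R+h-|t|\}$ to $M$ with $\E(u;0,B_{R+h})\leq\eps_1$. Then on $\{t\in I,\ |x|\leq R-|t|\}$ the map $u$ coincides with one of the global wave maps $\tilde u$ of Theorem \ref{small}, and
\begin{equation}\label{h2}
\sup_t\int_{\R^2}|\partial^2\tilde u(t)|^2\lesssim\int_{B_{R+h}}|\partial^2u(0)|^2+h^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Extend the data from $B_R$ by Lemma \ref{ext}. If $\eps_1$ is small then Theorem \ref{small} applies, and the solution $\tilde u$ agrees with $u$ on the stated region by (a). Lemma \ref{ext} and Theorem \ref{small}(i) give \eqref{h2} for $\nabla\partial\tilde u$. The remaining derivative is controlled by the equation $\partial_t^2\tilde u=\Delta\tilde u+O(|\partial\tilde u|^2)$ and the inequality $\|\partial\tilde u\|_{L^4_x}^2\lesssim\|\partial\tilde u\|_{L^2_x}\|\nabla\partial\tilde u\|_{L^2_x}$.
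\end{proof}

From now on $Q$ denotes the cylinder $[-1,1]\times B_3$.

\begin{lemma}[One-sided equipartition]\label{equi}
Let $u_n$ be wave maps given by Theorem \ref{small}, and suppose that $\|u_n-c_n\|_{L^2(Q)}\to0$ for some $c_n\in\R^N$. Then for every smooth real $\chi$ supported in the interior of $Q$,
$$\limsup_{n\to\infty}\int\chi^2\Lag[u_n]\leq0.$$
\end{lemma}

\begin{proof}
Put $w_n:=\chi(u_n-c_n)$. Both $w_n$ and $\partial w_n-\chi\partial u_n$ tend to zero in $L^2(\R^{1+2})$, and $\partial w_n$ is bounded there. By Plancherel's theorem,
\begin{equation}\label{planch}
\int\chi^2\Lag[u_n]=\int(|\xi|^2-\tau^2)|\hat w_n|^2\,d\tau d\xi+o(1).
\end{equation}
Fix $0<\sigma<1/4$. For large $\Lambda$ set
$$\Gamma:=\{|\xi|\geq2\Lambda,\ |\tau|\leq(1-2\sigma)|\xi|\},\qquad\Gamma':=\{|\xi|>\Lambda,\ |\tau|<(1-\sigma)|\xi|\}.$$
Summing Theorem \ref{small}(ii) gives $\|\widehat{\nabla u_n}\|_{L^2(\Gamma')}^2\lesssim(\sigma\Lambda)^{-1}$. Choose a Schwartz function $\chi'$ with compactly supported Fourier transform and $\|\chi-\chi'\|_{L^2_tL^\infty_x}\leq\sigma$. Then $\|(\chi-\chi')\nabla u_n\|_{L^2}\lesssim\sigma$ by the energy bound. If $\Lambda$ is large, the restriction of $\widehat{\chi'\nabla u_n}$ to $\Gamma$ depends only on the restriction of $\widehat{\nabla u_n}$ to $\Gamma'$, and so it has $L^2$ norm $O(\|\chi'\|_{L^\infty}(\sigma\Lambda)^{-1/2})$. Fixing $\Lambda$ large enough, we obtain
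$$\limsup_{n\to\infty}\|\widehat{\nabla w_n}\|_{L^2(\Gamma)}\lesssim\sigma.$$
Outside $\Gamma$ we have $|\xi|^2-\tau^2\leq4\Lambda^2+4\sigma|\xi|^2$. The upper limit of \eqref{planch} is therefore at most $O_\chi(\sigma)$, and we let $\sigma\to0$.
\end{proof}

\section{Null concentration implies regularity}\label{null-sec}

In this section we prove Theorem \ref{nullreg}. Let $u$ and $E$ be as in that theorem, and write $u_\lambda(t,x):=u(\lambda t,\lambda x)$. By \eqref{null}, for every compact set $Z\subset\{t>0,\ |x|\leq2t\}$ we have, as $\lambda\to0$,
\begin{align}
\int_Zf[u_\lambda]&\to0,\label{null1}\\
\int_Ze[u_\lambda]&\to0\quad\hbox{if $Z$ does not meet the cone }\{|x|=t\}.\label{null2}
\end{align}
Fix the parameters
$$\gamma:=2+100E/\eps_1,\qquad\eta:=\gamma^{-2}$$
and the region
$$\Omega:=\{1\leq t\leq2,\ |x|\leq(1+\eta/2)t\}.$$
For $0<\lambda\leq1$ define
$$H(\lambda):=\int_\Omega|\partial^2u_\lambda|^2,\qquad H^*(\lambda):=\max_{\lambda\leq\mu\leq1}H(\mu).$$
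The function $H$ is finite and continuous. Our aim is to show that it is bounded.

\begin{proposition}[Contraction of the $H^2$ norm]\label{contract}
Every $y\in\Omega$ has an open neighbourhood $U_y$ and a constant $C_y$ with the following property. For each $K\geq4\gamma$, and all $\lambda$ which are small enough depending on $u$, $y$ and $K$,
$$\int_{U_y}|\partial^2u_\lambda|^2\leq C_y\big(K^{-2}H^*(\lambda)+1\big).$$
Neither $U_y$ nor $C_y$ depends on $K$ or $\lambda$.
\end{proposition}

\begin{proof}
Write $y=(t_y,r_y\nu)$ with $r_y\geq0$ and $|\nu|=1$, and introduce the unit timelike vector
$$X:=\Big(\frac{\gamma+\gamma^{-1}}2,\ \frac{\gamma-\gamma^{-1}}2\,\nu\Big).$$
Choose $0<\delta<1$ so small that the point $z:=y-3\delta X=(t_z,r_z\nu)$ obeys
\begin{equation}\label{vertex}
0<t_z\leq2,\qquad-t_z<r_z<(1+\eta)t_z.
\end{equation}
Let $(t',x')$ be Lorentz coordinates with origin $z$ and $\partial_{t'}=X$. The solid future cone of $z$ is
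$$J:=\{|x'|\leq t'\}=\{|x-r_z\nu|\leq t-t_z\}.$$
We set
$$U_y:=\{|t'-3\delta|<\delta,\ |x'|<\delta\},\qquad\Sigma:=J\cap\{K\leq t'\leq2K\}.$$

\emph{Step 1: the $H^2$ norm on $\Sigma$.} On $J$ we have $\gamma^{-1}t'\leq t-t_z\leq\gamma t'$, and $|x|\leq t+2\eta$ by \eqref{vertex}. Since $K\geq4\gamma$, it follows that
\begin{equation}\label{where}
\Sigma\subset\{K/\gamma\leq t\leq3\gamma K,\ |x|\leq(1+\eta/2)t\}.
\end{equation}
So $\Sigma$ is covered by $O_\gamma(1)$ dilates $\mu\Omega$ with $K/\gamma\leq\mu\leq3\gamma K$. By scaling, $\int_{\mu\Omega}|\partial^2u_\lambda|^2=\mu^{-1}H(\mu\lambda)$. For $\lambda\leq1/(3\gamma K)$ we conclude that
\begin{equation}\label{sigmah2}
\int_\Sigma|\partial^2u_\lambda|^2\lesssim_\gamma K^{-1}H^*(\lambda).
\end{equation}

\emph{Step 2: the energy on $\Sigma$ in the new frame.} We claim that $J$ meets the cone $\{|x|=t\}$ only inside the open sector
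$$\mathcal O:=\{x\neq0,\ \nu\cdot\omega>1-\eta\}.$$
Indeed, if $(t,t\omega)\in J$ then
$$t-r_z\,\nu\cdot\omega=\omega\cdot(t\omega-r_z\nu)\leq t-t_z.$$
Thus $r_z\,\nu\cdot\omega\geq t_z$. By \eqref{vertex} this forces $r_z>0$ and $\nu\cdot\omega>(1+\eta)^{-1}>1-\eta$, as claimed.

Let $e'$ be the energy density of $u_\lambda$ in the primed coordinates. We have $e'\lesssim_\gamma e$ everywhere, so $\int_{\Sigma\setminus\mathcal O}e'\to0$ as $\lambda\to0$ by the claim and \eqref{null2}. On $\mathcal O$ we decompose
$$du_\lambda=(\partial_tu_\lambda)\,\ell+(\nabla u_\lambda+\omega\,\partial_tu_\lambda)\cdot dx,\qquad\ell:=dt-\omega\cdot dx.$$
The covector $\ell$ is null, so the squares of its primed components add up to $2\ell(X)^2$. Also
$$0<\ell(X)=\gamma^{-1}+(1-\nu\cdot\omega)\frac{\gamma-\gamma^{-1}}2\leq\tfrac32\gamma^{-1}\quad\hbox{on }\mathcal O.$$
Hence, on $\mathcal O$,
$$e'\leq2\ell(X)^2|\partial_tu_\lambda|^2+O_\gamma(f)\leq9\gamma^{-2}e+O_\gamma(f).$$
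By \eqref{where}, $\int_\Sigma e\leq3\gamma KE$. Using \eqref{null1} and the choice of $\gamma$, we obtain
\begin{equation}\label{sigmaen}
\limsup_{\lambda\to0}\int_\Sigma e'\leq\frac{27KE}{\gamma}<\frac{K\eps_1}3.
\end{equation}

\emph{Step 3: applying the small energy theorem.} The set $\Sigma$ is foliated by the discs $D_s:=\{t'=s,\ |x'|\leq s\}$ with $K\leq s\leq2K$, and $dtdx=dt'dx'$. Let $\lambda$ be small. By \eqref{sigmah2}, \eqref{sigmaen} and Markov's inequality, there is an $s$ for which both
$$\int_{D_s}e'\,dx'\leq\eps_1\qquad\hbox{and}\qquad\int_{D_s}|\partial^2u_\lambda|^2\,dx'\lesssim_\gamma K^{-2}H^*(\lambda).$$
Primed and unprimed second derivatives are comparable, with constants depending only on $\gamma$. Apply Lemma \ref{local} in the primed coordinates, backwards from $t'=s$, with $R=s-\delta$ and $h=\delta$. The resulting global map coincides with $u_\lambda$ on $\{|x'|\leq t'-\delta,\ t'\leq s\}$, which contains $U_y$. Integrating \eqref{h2} over $|t'-3\delta|<\delta$ gives
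$$\int_{U_y}|\partial^2u_\lambda|^2\lesssim_\gamma K^{-2}H^*(\lambda)+\delta^{-2}.$$
As $\delta$ was chosen before $K$ and $\lambda$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nullreg}]
Cover $\Omega$ by finitely many of the $U_y$, and let $C$ be the sum of the corresponding $C_y$. Only now do we choose $K$, so large that $CK^{-2}\leq1/2$. There is then $\lambda_0>0$ such that
$$H(\lambda)\leq\tfrac12H^*(\lambda)+C\qquad\hbox{for }0<\lambda\leq\lambda_0.$$
Given $\lambda$, let $\mu$ be a point where $H$ attains its maximum over $[\lambda,1]$. If $\mu\leq\lambda_0$, then $H^*(\mu)=H(\mu)$ and so $H(\mu)\leq2C$. Otherwise $H(\mu)\leq H^*(\lambda_0)$. Thus $H$ is bounded on $(0,1]$.

It follows that $\partial u_\lambda$ is bounded in $H^1(\Omega)$, and hence in $L^6(\Omega)$. By H\"older's inequality, the integral of $e[u_\lambda]$ over the part of $\Omega$ within distance $\sigma$ of the cone is $O_u(\sigma^{2/3})$, uniformly in $\lambda$. Together with \eqref{null2} this shows that
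$$\int_1^2\E(u_\lambda;t,B_{2t})\,dt\to0\qquad\hbox{as }\lambda\to0.$$
In particular $\E(u;t_0,B_{2t_0})\leq\eps_1$ for some $t_0>0$. By Lemma \ref{local} with $R=3t_0/2$ and $h=t_0/2$, the map $u$ coincides with a globally smooth map on $\{0<t\leq t_0,\ |x|\leq t+t_0/2\}$.
\end{proof}

\section{Approximate self-similarity implies interior decay}\label{self-sec}

We return to the target $\H$, and let $\eps_1$ be the constant of Lemma \ref{local} for its compact quotient $M$. Put
$$S:=t\partial_t+x\cdot\nabla,\qquad\Cone:=\{1\leq t\leq4,\ |x|\leq t\}.$$
The goal of this section is the following.

\begin{proposition}[Interior decay]\label{interior}
Let $\phi_n:[1,4]\times\R^2\to\H$ be classical wave maps of energy at most $E$ such that
\begin{equation}\label{selfsim}
\int_1^4\int_{|x|=t}f[\phi_n]\to0,\qquad\int_\Cone|S\phi_n|^2\to0.
\end{equation}
Then there are times $t_n\in[2,3]$ such that $\E(\phi_n;t_n,B_{\alpha t_n})\to0$ for every $0<\alpha<1$.
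\end{proposition}

Implied constants in this section may depend on $E$.

\subsection{A convex function}

For $p\in\H$ let $b_p:=\log\cosh d(\cdot,p)$, so that $0\leq b_p\leq d(\cdot,p)$ and $|db_p|\leq1$. The function $\cosh d(\cdot,p)$ is the restriction of a linear function to the hyperboloid, and so its Hessian is the function itself times the metric. Hence $\Hess\,b_p(V,V)=|V|^2-db_p(V)^2$, and
$$\frac{|V|^2}{\cosh^2d(\cdot,p)}\leq\Hess\,b_p(V,V)\leq|V|^2.$$

\begin{lemma}[Convexity inequality]\label{convex}
Let $\phi$ be a wave map into $\H$, let $F:=b_p\circ\phi$, and let $Y=\partial_t+v\cdot\nabla$ with $|v|\leq1$. Then, pointwise,
$$\Box F\geq(1-|v|^2)\frac{|\nabla\phi|^2}{\cosh^2d(\phi,p)}-4|\partial\phi||Y\phi|.$$
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm defined by $\Hess\,b_p$. By \eqref{wm}, $\Box F=\|\nabla\phi\|^2-\|\partial_t\phi\|^2$. Now square the inequality $\|\partial_t\phi\|\leq|v|\,\|\nabla\phi\|+|Y\phi|$, and use $|Y\phi|\leq\sqrt2|\partial\phi|$.
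\end{proof}

\subsection{Weak convergence at all scales}

We first use convexity on the whole cone.

\begin{lemma}[Unit scale]\label{unit}
There are $p_n\in\H$ such that $d(\phi_n,p_n)\to0$ in measure on $\Cone$.
\end{lemma}

\begin{proof}
Parametrise the lateral boundary of $\Cone$ by the rectangle $(t,\vartheta)\in[1,4]\times[0,2\pi]$. By \eqref{fform} and \eqref{selfsim}, the tangential derivatives of $\phi_n$ tend to zero in $L^2$ there. By \eqref{poincare} we can choose $p_n$ so that the functions $F_n:=b_{p_n}\circ\phi_n\geq0$ obey
\begin{equation}\label{lateral}
\int_1^4\int_{|x|=t}(F_n+|LF_n|)\to0.
\end{equation}
Put $I_n(t):=\int_{B_t}F_n$ and $J_n(t):=\int_{B_t}\partial_tF_n$. Then
$$I_n'=J_n+\int_{|x|=t}F_n,\qquad J_n'=-\int_{B_t}\Box F_n+\int_{|x|=t}LF_n.$$
Lemma \ref{convex} with $v=x/t$ gives $\Box F_n\geq-4|\partial\phi_n||S\phi_n|$ on $\Cone$. Fix a non-negative, non-zero $\varphi\in C_c^\infty((1,4))$. Integrating by parts twice, and using \eqref{lateral} and \eqref{selfsim}, we find
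$$\int\varphi''I_n\,dt=-\int_\Cone\varphi\,\Box F_n+o(1)\leq o(1).$$
On the other hand $(t^{-2}I_n)'=t^{-3}\int_{B_t}SF_n$, which tends to zero in $L^1([1,4])$. So $I_n(t)=t^2I_n(1)+o(1)$ uniformly in $t$, and the last display becomes $2I_n(1)\int\varphi\leq o(1)$. Since $I_n\geq0$, we deduce that $I_n\to0$ uniformly. The claim follows.
\end{proof}

Next we select the times. The functions $h_n(t):=\int_{B_t}|S\phi_n|^2$ tend to zero in $L^1([1,4])$. By the Hardy--Littlewood maximal inequality there are $t_n\in[2,3]$ with
\begin{equation}\label{maximal}
\sup_{0<r\leq1}\frac1r\int_{|t-t_n|\leq r}h_n(t)\,dt\to0.
\end{equation}
Fix $0<\alpha<1$, and consider any points and radii with
\begin{equation}\label{scales}
|x_n|\leq\alpha t_n,\qquad0<r_n\leq(1-\alpha)/10.
\end{equation}
For $|t|\leq2$ define
$$\psi_n(t,x):=\phi_n(t_n+r_nt,x_n+r_nx),\qquad v_n:=\frac{x_n+r_nx}{t_n+r_nt},\qquad Y_n:=\partial_t+v_n\cdot\nabla.$$
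The cone $\Cone$ corresponds to the region $|v_n|\leq1$. By scaling and \eqref{maximal},
\begin{equation}\label{ysmall}
\int_{|t|\leq2,\ |v_n|\leq1}|Y_n\psi_n|^2\leq\frac1{r_n}\int_{|t-t_n|\leq2r_n}h_n\to0.
\end{equation}
By \eqref{scales} we have $|v_n|\leq(1+\alpha)/2$ on $Q$.

\begin{lemma}[All scales]\label{weak}
Let $c_n$ be the mean of $\iota\circ\psi_n$ over $Q$. Then $\|\iota\circ\psi_n-c_n\|_{L^2(Q)}\to0$.
\end{lemma}

\begin{proof}
It is enough to show that every subsequence has a further subsequence along which the claim holds. If $r_n$ is bounded below, the claim follows from Lemma \ref{unit}, because $\iota$ is bounded and Lipschitz. So we may assume that $r_n\to0$ and $x_n/t_n\to v$, where $|v|\leq\alpha$. Then $v_n\to v$ locally uniformly. With $Y:=\partial_t+v\cdot\nabla$, it follows from \eqref{ysmall} and the energy bound that
\begin{equation}\label{yconst}
Y\psi_n\to0\quad\hbox{in }L^2([-2,2]\times B_R)\hbox{ for every }R.
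\end{equation}
By \eqref{poincare} there are $p_n$ with $\int_Qd(\psi_n,p_n)\lesssim1$. Put $F_n:=b_{p_n}\circ\psi_n$.

Let $\chi=\varphi(t)\zeta(x)$, where $\varphi\in C_c^\infty((-2,2))$ and $\zeta\in C_c^\infty(\R^2)$ take values in $[0,1]$, and equal $1$ on $[-1,1]$ and $B_3$ respectively. Since
$$\Box=\Delta-(v\cdot\nabla)^2-(\partial_t-v\cdot\nabla)Y,$$
one integration by parts and \eqref{yconst} give $|\int\chi\,\Box F_n|\lesssim\|\nabla\zeta\|_{L^2(\R^2)}+o(1)$. By Lemma \ref{convex} and \eqref{yconst},
$$\limsup_{n\to\infty}\int_Q\frac{|\nabla\psi_n|^2}{\cosh^2d(\psi_n,p_n)}\lesssim_\alpha\|\nabla\zeta\|_{L^2(\R^2)}.$$
A logarithmic cutoff makes the right-hand side as small as we please, so the left-hand side is zero.

Given $A>0$, the part of $Q$ where $d(\psi_n,p_n)>A$ has measure $O(1/A)$. Applying Cauchy--Schwarz on this set and on its complement, we get $\limsup_n\int_Q|\nabla\psi_n|\lesssim A^{-1/2}$. Thus $\nabla\psi_n\to0$ in $L^1(Q)$, and the same holds for $\partial_t\psi_n$ by \eqref{yconst}. By Poincar\'e's inequality $\iota\circ\psi_n-c_n\to0$ in $L^1(Q)$. As these functions are uniformly bounded, they also converge in $L^2(Q)$.
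\end{proof}

\subsection{Strong convergence}

The weak convergence just obtained can be upgraded wherever the energy is small.

\begin{lemma}[Small energy implies vanishing energy]\label{vanish}
Suppose that \eqref{scales} holds and that $\E(\phi_n;t_n,B(x_n,8r_n))\leq\eps_1$. Then $\E(\phi_n;t_n,B(x_n,r_n))\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{local} with $R=h=4$, the map $\iota\circ\psi_n$ coincides on $Q$ with a wave map from Theorem \ref{small}. Let $\chi$ be smooth, supported in the interior of $Q$, and equal to $1$ on $[-\frac12,\frac12]\times B_2$. Lemmas \ref{weak} and \ref{equi} give $\int\chi^2\Lag[\psi_n]\leq o(1)$.

On $Q$ we have $|\partial_t\psi_n|\leq\frac{1+\alpha}2|\nabla\psi_n|+|Y_n\psi_n|$. Hence there are constants $C_\alpha,C_\alpha'>0$ with
$$e[\psi_n]\leq C_\alpha\Lag[\psi_n]+C_\alpha'|Y_n\psi_n|^2\quad\hbox{on }Q.$$
By \eqref{ysmall} it follows that $\int\chi^2e[\psi_n]\to0$. Finally, \eqref{locen} gives $\E(\psi_n;0,B_1)\leq\E(\psi_n;t,B_2)$ for $|t|\leq1/2$, and we integrate this in $t$.
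\end{proof}

\begin{proof}[Proof of Proposition \ref{interior}]
Put $w_n(x):=\alpha t_n-|x|$ and $\theta_0:=(1-\alpha)/10$. For $0\leq\theta\leq\theta_0$ let
$$\kappa_n(\theta):=\sup_{|x|<\alpha t_n}\E\big(\phi_n;t_n,B(x,\theta w_n(x))\big).$$
For each $n$ this is a continuous non-decreasing function of $\theta$ which vanishes at $0$. On $B(x,\theta w_n(x))$ we have $w_n\geq w_n(x)/2$, and this disc is covered by $O(1)$ discs of radius $\theta w_n(x)/16$ centred in it. Therefore
\begin{equation}\label{double}
\kappa_n(\theta)\lesssim\kappa_n(\theta/8).
\end{equation}
Let $\theta_n>0$ be the largest $\theta\leq\theta_0$ with $\kappa_n(\theta)\leq\eps_1$. Lemma \ref{vanish} applies to any choice of $|x_n|<\alpha t_n$, with $r_n=\theta_nw_n(x_n)/8$, and so $\kappa_n(\theta_n/8)\to0$. By \eqref{double}, $\kappa_n(\theta_n)\to0$. By continuity this forces $\theta_n=\theta_0$ for large $n$, and so $\kappa_n(\theta_0)\to0$.

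For $\alpha'<\alpha$, the disc $B_{\alpha't_n}$ is covered by $O_{\alpha,\alpha'}(1)$ of the discs $B(x,\theta_0w_n(x))$. Hence $\E(\phi_n;t_n,B_{\alpha't_n})\to0$. The times $t_n$ do not depend on $\alpha$, and $\alpha'<\alpha<1$ were arbitrary.
\end{proof}

\section{Negative curvature implies null concentration}\label{mor-sec}

It remains to prove Theorem \ref{negnull}. Let $\phi$ be as in that theorem and let $E$ be its energy; implied constants may depend on $E$. By \eqref{flux}, $\E(\phi;t,B_t)$ decreases to a limit $E_*$ as $t\to0$. Thus the flux
$$\Phi(t):=\int_0^t\int_{|x|=s}f\,ds=\E(\phi;t,B_t)-E_*$$
tends to zero as $t\to0$.

\subsection{The exterior of the cone}

For $t\leq\min(a,t_0)$, \eqref{locen} gives $\E(\phi;t,B_{2t})\leq\E(\phi;t_0,B_{t_0+a})$. Letting $t\to0$, then $a\to0$, and then $t_0\to0$, we see that $\limsup_{t\to0}\E(\phi;t,B_{2t})\leq E_*$. So the energy in $t\leq|x|\leq2t$ tends to zero. Since $f\leq2e$, this disposes of the exterior part of \eqref{null}.

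\subsection{The interior of the cone}

For $|x|\leq t$ put
$$q:=e+\frac xt\cdot P=\Big(1-\frac{|x|}t\Big)e+\frac{|x|}tf,\qquad G(t):=\int_{B_t}q(t,x)\,dx.$$
By \eqref{fform} we have $f/2\leq q\leq2e$, and the integrand in \eqref{null} is at most $3q$. It therefore suffices to show that
\begin{equation}\label{goal}
G(t)\to0\quad\hbox{as }t\to0.
\end{equation}
For $a>0$ define
$$S_a:=S+a\partial_t,\qquad\rho_a:=\sqrt{(t+a)^2-|x|^2},\qquad W_a(t):=\int_{B_t}\frac{tq+ae}{\rho_a}\,dx.$$
When $|x|\leq t$ and $a\leq t$ we have $\sqrt{at}\leq\rho_a\leq2t$. Hence
\begin{equation}\label{compare}
\tfrac12G(t)\leq W_a(t)\leq(t/a)^{1/2}G(t)+(a/t)^{1/2}E\qquad\hbox{for }a\leq t.
\end{equation}

\begin{lemma}[Morawetz estimate]\label{morawetz}
For $a>0$ and $0<t_1\leq t_2\leq2$,
$$W_a(t_2)+\int_{t_1}^{t_2}\int_{B_t}\frac{|S_a\phi|^2}{\rho_a^3}\,dxdt\leq W_a(t_1)+(1+2t_2/a)^{1/2}\,\Phi(t_2).$$
\end{lemma}

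\begin{proof}
We have $\partial^\alpha S_a^\beta=g^{\alpha\beta}$, $\partial^\alpha(\rho_a^{-1})=\rho_a^{-3}S_a^\alpha$ and $g(S_a,S_a)=-\rho_a^2$. Therefore
$$\partial^\alpha\big(\rho_a^{-1}T_{\alpha\beta}S_a^\beta\big)=-\frac{\Lag}{2\rho_a}+\frac{|S_a\phi|^2+\frac12\rho_a^2\Lag}{\rho_a^3}=\frac{|S_a\phi|^2}{\rho_a^3}.$$
The time component of this current is the integrand of $W_a$. Integrating over $B_t$ gives
$$W_a'(t)+\int_{B_t}\frac{|S_a\phi|^2}{\rho_a^3}=\int_{|x|=t}\frac{T(L,S_a)}{\rho_a}.$$
On $|x|=t$ we have $S_a=tL+a\partial_t$ and $\rho_a^2=a(2t+a)$, so that $T(L,S_a)=t|L\phi|^2+af\leq(2t+a)f$. Now integrate in $t$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $T_n\to0$ be arbitrary, and put $\delta_n:=\Phi(T_n)+1/n$ and $a_n:=\delta_nT_n$. We take $n$ large throughout. By \eqref{compare}, $W_{a_n}(a_n)\leq3E$. Lemma \ref{morawetz} then gives
\begin{equation}\label{bounded}
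\sup_{a_n\leq t\leq T_n}W_{a_n}(t)+\int_{a_n}^{T_n}\int_{B_t}\frac{|S_{a_n}\phi|^2}{\rho_{a_n}^3}\,dxdt\lesssim1.
\end{equation}

We first find an earlier time at which $G$ is small. The number of disjoint intervals $[s,4s]$ that fit into $[\delta_n^{1/2}T_n,T_n]$ tends to infinity. So on one of them, say $[s_n,4s_n]$, the double integral in \eqref{bounded} is $o(1)$. On that interval $\rho_{a_n}\leq5s_n$. Since also $a_n/s_n\to0$, the energy bound lets us replace $S_{a_n}$ by $S$, and we obtain
$$s_n^{-3}\int_{s_n}^{4s_n}\int_{B_t}|S\phi|^2\,dxdt\to0.$$
Thus the maps $\phi_n(t,x):=\phi(s_nt,s_nx)$ obey \eqref{selfsim}. Proposition \ref{interior} supplies times $\sigma_n\in[2s_n,3s_n]$ with $\E(\phi;\sigma_n,B_{\alpha\sigma_n})\to0$ for every $\alpha<1$. In the annulus $\alpha\sigma_n\leq|x|\leq\sigma_n$ we have $\rho_{a_n}/\sigma_n\leq(1-\alpha^2)^{1/2}+o(1)$ at time $\sigma_n$. Hence
$$G(\sigma_n)\leq2\E(\phi;\sigma_n,B_{\alpha\sigma_n})+\big((1-\alpha^2)^{1/2}+o(1)\big)W_{a_n}(\sigma_n).$$
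Using \eqref{bounded} and letting $\alpha\to1$, we conclude that $G(\sigma_n)\to0$.

We now carry this forward to time $T_n$. Fix $0<\theta<1$, and apply Lemma \ref{morawetz} on $[\sigma_n,T_n]$ with $a=\theta\sigma_n$. By \eqref{compare} and the bound $T_n/\sigma_n\leq\delta_n^{-1/2}$,
$$\tfrac12G(T_n)\leq\theta^{-1/2}G(\sigma_n)+\theta^{1/2}E+\big(1+2\theta^{-1}\delta_n^{-1/2}\big)^{1/2}\delta_n.$$
Letting $n\to\infty$ and then $\theta\to0$ gives $G(T_n)\to0$.
\end{proof}

This proves Theorem \ref{negnull}, and with it Theorem \ref{main}.

\appendix

\section{An extension lemma}\label{ext-sec}

Here we prove the extension result used in Lemma \ref{local}. Small energy does not confine a map to a coordinate chart, so rather than cut off in the target we fold the domain.

\begin{lemma}[Extension with a thin margin]\label{ext}
Let $0<h\leq R$, and let $(u_0,u_1)$ be smooth data on $B_{R+h}$ for a map into $M\subset\R^N$. Put
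$$A_1:=\int_{B_{R+h}}|\nabla u_0|^2+|u_1|^2,\qquad A_2:=\int_{B_{R+h}}|\nabla^2u_0|^2+|\nabla u_1|^2.$$
Then there are smooth data $(\tilde u_0,\tilde u_1)$ on $\R^2$ for a map into $M$, equal to $(u_0,u_1)$ on $B_R$ and constant outside a compact set, such that
$$\int_{\R^2}|\nabla\tilde u_0|^2+|\tilde u_1|^2\lesssim A_1,\qquad\int_{\R^2}|\nabla^2\tilde u_0|^2+|\nabla\tilde u_1|^2\lesssim A_2+h^{-2}A_1.$$
The implied constants are absolute.
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. We may also assume that $A_1>0$, as otherwise the data are constant. Put $\kappa:=\frac12\log(1+h)$, which is comparable to $h$. Mollifying $|z|$ produces a smooth function $\varphi(z)\geq|z|$, equal to $|z|$ for $|z|\geq\kappa$, with $|\varphi'|\leq1$ and $|\varphi''|\lesssim1/\kappa$. For $a\in[\kappa,2\kappa]$, and with $l:=\log|x|$, define
$$\sigma_a(l):=a-\varphi(l-a),\qquad w(x):=\exp(\sigma_a(l)-l),\qquad\Psi(x):=w(x)x.$$
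We have $\sigma_a(l)\leq\min(l,a)$, and $\sigma_a(l)=l$ for $l\leq0$. Hence $0<w\leq1$, and $\Psi$ is a smooth map from $\R^2$ to $B_{1+h}$ which is the identity on $B_1$. Differentiation gives
$$|\nabla\Psi|\lesssim w,\qquad|\nabla^2\Psi|+|\nabla w|\lesssim w/h.$$
Set $\tilde u_0:=u_0\circ\Psi$ and $\tilde u_1:=w\,(u_1\circ\Psi)$. These are data for a map into $M$. If $g_1,g_2$ denote the integrands of $A_1,A_2$, then
\begin{equation}\label{chain}
\begin{split}
|\nabla\tilde u_0|^2+|\tilde u_1|^2&\lesssim w^2\,(g_1\circ\Psi),\\
|\nabla^2\tilde u_0|^2+|\nabla\tilde u_1|^2&\lesssim w^2\,\big((g_2+h^{-2}g_1)\circ\Psi\big).
\end{split}
\end{equation}

For $i=1,2$ and $s\leq2\kappa$ let $G_i(s):=\exp(2s)\int_{S^1}g_i(\exp(s)\omega)\,d\omega$, so that $\int G_i\,ds=A_i$. In polar coordinates,
$$\int_{\R^2}w^2\,(g_i\circ\Psi)\,dx=\int_\R G_i(\sigma_a(l))\,dl.$$
On each of the two half-lines where $|l-a|\geq\kappa$, the function $\sigma_a$ has slope $\pm1$. Together they contribute at most $2A_i$. The contribution of $|l-a|\leq\kappa$, averaged over $a$, is
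$$\frac1\kappa\int_{-\kappa}^\kappa\int_\kappa^{2\kappa}G_i(a-\varphi(z))\,dadz\leq2A_i.$$
By Markov's inequality there is an $a$ with $\int w^2(g_i\circ\Psi)\leq12A_i$ for both $i$. With \eqref{chain} this gives the two estimates.

Finally we make the data constant near infinity. For large $|x|$ we have $w=\exp(2a)|x|^{-2}$. Replace $w$ by $w\,\zeta(x/\Lambda)$ in the definitions of $\Psi$, $\tilde u_0$ and $\tilde u_1$, where $\zeta$ is a smooth cutoff with values in $[0,1]$ which equals $1$ on $B_1$. The data then equal $(u_0(0),0)$ outside a compact set. On $|x|\geq\Lambda$ each of $w$, $\nabla w$, $\nabla\Psi$ and $\nabla^2\Psi$ is $O(|x|^{-2})$, so the two integrals change by $O_{u_0,u_1}(\Lambda^{-2})$. This is acceptable for large $\Lambda$, since $A_1>0$.
\end{proof}

\end{document}
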